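\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Mn}{{\mathbb M}_n}
\newcommand{\cb}{\Lambda_{\mathrm{cb}}}

\begin{document}

\title{A $II_1$ factor with only trivial regular subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a separable $II_1$ factor which is not a cocycle crossed product by any infinite group, and each of whose regular subalgebras is either finite-dimensional or the relative commutant of a finite-dimensional algebra. This proves two conjectures of Fern\'andez Quero, Ioana and Tan.
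\end{abstract}

\maketitle

Fern\'andez Quero, Ioana and Tan \cite{FIT} recently found the first separable $II_1$ factors that are not crossed products $B\rtimes G$ with $G$ infinite. (Earlier obstructions, such as those of \cite{Voi} and \cite{OP}, need $B$ to be amenable.) Their results allow scalar and finite-dimensional 2-cocycles but not general ones, and in \cite[\S1.3]{FIT} they make two conjectures. One is that some separable $II_1$ factor is not a cocycle crossed product by any infinite group. The other, an analogue of the normal subgroup theorem of Margulis, is that in some separable $II_1$ factor every regular subalgebra has finite dimension or finite index. We prove both in Theorem \ref{main}. They follow from a more general result, Theorem \ref{couplings}: for every countable group $G$ there is a factor $M=B\rtimes G$ such that every bimodule of finite index \emph{relative to an arbitrary auxiliary algebra $N$} comes from a unitary representation of $G$. For $N=\C$, such factors were known from \cite{Vaes09} and \cite{FR}.

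Our construction has a parallel in the analysis by Kodiyalam and Sunder \cite{KS} of the crossed product of the tensor algebra of a Kac algebra $H$ by $H$. They show, through free cumulants, that it is freely generated by $H$ and one further variable $X$, and that the words $aXb$, with $a,b\in H$, fill its component of degree one. Thus a crossed product can be made by adjoining a free variable, and its structure can be read off from the words that are linear in that variable. We use the first half of this observation to build in the group $G$, and linear words also appear when we exclude everything else. If free variables $x,y$ are adjoined to a factor $T$, then a symmetry which respects the algebras attached to $x$, $y$ and $x+uy$, for generators $u$ of $T$, must send $y$ to a linear word, and the coefficient of that word trivialises the symmetry on $T$. To make all symmetries respect these algebras, we glue property (T) factors along them. Such gluing goes back to \cite{IPP} and is also the method of \cite{FIT}. There, however, the amalgam is put in general position with respect to countably many embeddings, whereas we must allow all $N$ at once and use no genericity.

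In \S1 we set up the bimodules to be studied, and in \S2 we gather what is needed from rigidity theory. The factor is constructed in \S3. The main work is done in \S4, where we show that the property (T) factors cannot move, and in \S5, where we compute with the free variables. The conjectures are deduced in \S6.

\section{Bimodules and couplings}

All von Neumann algebras have separable preduals and carry fixed faithful normal tracial states, denoted $\tau$. Between algebras, $\otimes$ is the von Neumann algebra tensor product.

A $D$-$Q$-bimodule is \emph{right-finite} if it is finitely generated over $Q$, that is, of the form $p(\C^n\otimes L^2(Q))$ with $D$ acting through a homomorphism into $p\Mn(Q)p$. It is \emph{weakly mixing} if it has no non-zero right-finite subbimodule. For $D\subseteq p\Mn(M)p$ and $Q\subseteq M$, Popa's notation $D\prec Q$ of \cite{Popa06} means that the $D$-$Q$-bimodule $p(\C^n\otimes L^2(M))$ is not weakly mixing. If $H$ and $K$ are $D$-$Q$-bimodules, then $H\otimes_Q\overline K$ is the $L^2$-space of $Q$-linear operators from $K$ to $H$. By polar decomposition and the spectral theorem, it has a non-zero $D$-central vector if and only if $H$ and $K$ have isomorphic non-zero right-finite subbimodules.

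A $D$-$Q$-bimodule is \emph{coarse} if it embeds in a multiple of $L^2(D)\otimes L^2(Q)$. Coarseness passes to direct sums, to restrictions, and to Connes products with arbitrary bimodules. When $D$ is diffuse, it implies weak mixing. As in \cite{Popa21}, a subalgebra $Q\subseteq M$ is coarse if $L^2(M)\ominus L^2(Q)$ is a coarse $Q$-$Q$-bimodule. This relation is transitive, and for a $II_1$ factor $Q$ it implies $Q'\cap M=\C$. For an amalgamated free product $Q=Q_1*_SQ_2$, the decomposition of $L^2(Q)$ into reduced words gives two facts.
\begin{itemize}
\item[(F1)] $L^2(Q)\ominus L^2(Q_1)$ is a sum of Connes products over $S$, each having $L^2(Q_2)\ominus L^2(S)$ among its terms. So $Q_1\subseteq Q$ is coarse if $S\subseteq Q_2$ is.
\item[(F2)] As a $Q_1$-$Q_2$-bimodule, $L^2(Q)\cong L^2(Q_1)\otimes_SL\otimes_SL^2(Q_2)$ for some $S$-$S$-bimodule $L$.
\end{itemize}

Fix an auxiliary algebra $N$. We call a $D$-$(Q\otimes N)$-bimodule $H$ \emph{admissible} if it is coarse as a $D$-$N$-bimodule; for $N=\C$ this is automatic. If $L$ is a $Q$-$P$-bimodule, we regard $H\otimes_QL=H\otimes_{Q\otimes N}(L\otimes L^2(N))$ as a $D$-$(P\otimes N)$-bimodule.

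\begin{lemma}\label{mixing}
Let $L$ be a $Q$-$P$-bimodule.
\begin{itemize}
\item[(1)] If $H$ is a weakly mixing $D$-$Q$-bimodule, then $H\otimes_QL$ is weakly mixing.
\item[(2)] If $D$ is diffuse, $H$ is an admissible $D$-$(Q\otimes N)$-bimodule and $L$ is coarse, then $H\otimes_QL$ is a weakly mixing $D$-$(P\otimes N)$-bimodule.
\end{itemize}
\end{lemma}

\begin{proof}
A non-zero right-finite $K\subseteq H\otimes_QL$ gives a non-zero central vector in $H\otimes_Q(L\otimes_P\overline K)$, and hence a non-zero right-finite subbimodule of $H$. This proves (1). In (2), $H\otimes_QL$ embeds in a multiple of $H\otimes L^2(P)$, which is a coarse $D$-$(P\otimes N)$-bimodule.
\end{proof}

For a $D$-$(M\otimes N)$-bimodule $H$ and $Q\subseteq M$, let $H^r(D,Q)$ be the closed span of the right-finite $D$-$(Q\otimes N)$-subbimodules of $H$. It is orthogonal to every weakly mixing $D$-$(Q\otimes N)$-subbimodule.

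\begin{lemma}\label{induce}
Let $D$ be diffuse, $Q\subseteq M$ coarse, and $H$ an admissible $D$-$(M\otimes N)$-bimodule.
\begin{itemize}
\item[(1)] If $H=K\otimes_QL^2(M)$, where $K$ is spanned by right-finite $D$-$(Q\otimes N)$-subbimodules, then $K=H^r(D,Q)$.
\item[(2)] In general, the inclusion of $H^r(D,Q)$ in $H$ extends to an isomorphism of $H^r(D,Q)\otimes_QL^2(M)$ onto the closed span of $H^r(D,Q)M$.
\end{itemize}
\end{lemma}

\begin{proof}
In (1), $H\ominus K=K\otimes_Q(L^2(M)\ominus L^2(Q))$ is weakly mixing by Lemma \ref{mixing}(2), which proves the claim. It follows that every bimodular projection of $K\otimes_QL^2(M)$ preserves $K$, and so has range $K_1\otimes_QL^2(M)$ for some $K_1\subseteq K$.

For (2), take a maximal orthogonal family of subbimodules $K_i\otimes_QL^2(M)$ of $H$ with $K_i$ right-finite, and let $H_0$ be the orthogonal complement of their sum. Suppose that $H_0$ contains a non-zero right-finite $D$-$(Q\otimes N)$-bimodule $K$. Then
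$$H_0\otimes_{M\otimes N}\overline{K\otimes_QL^2(M)}=H_0\otimes_{Q\otimes N}\overline K$$
has a non-zero central vector. So $H_0$ contains a copy of a non-zero $K_1\otimes_QL^2(M)$, against maximality. Hence $H_0$ is weakly mixing over $Q\otimes N$, and $H^r(D,Q)=\oplus_iK_i$ by (1).
\end{proof}

\begin{definition}
A \emph{coupling} of a $II_1$ factor $M$ is an $M$-$M$-bimodule $H$ together with a commuting right action of some von Neumann algebra $N$, such that $H$ is a finitely generated normal module both over $M\otimes N^{op}$, through the left action of $M$, and over $M\otimes N$, through the right action of $M$.
\end{definition}

These are, in substance, the von Neumann couplings of Ishan, Peterson and Ruth \cite{IPR} between $M$ and itself. A coupling is an admissible right-finite $M$-$(M\otimes N)$-bimodule, and its conjugate is a coupling with auxiliary algebra $N^{op}$. So each statement about couplings has a mirror image. The mirror image of $H^r(D,Q)$ is denoted $H^l(Q,D)$. Couplings of $M$ and of an amplification $M^t$ correspond to each other under Morita equivalence.

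Couplings arise from crossed products through the comultiplication of Popa and Vaes \cite{PV}. Let the $II_1$ factor $Q$ be a cocycle crossed product $B_1\rtimes_{\sigma,c}G_1$, with canonical unitaries $w_g$. Define $\Delta:Q\to Q\otimes L(G_1)$ by $\Delta(bw_g)=bw_g\otimes\lambda_g$, and let $H_\Delta$ be $L^2(Q\otimes L(G_1))$ with $Q$ acting on the left through $\Delta$. The unitary $m\otimes\lambda_h\mapsto\Delta(m)(1\otimes\lambda_h)$ commutes with the right action of $L(G_1)$ and carries the left action of $m\otimes1$ to that of $\Delta(m)$. Hence $H_\Delta$ is a coupling.

\begin{lemma}\label{crossed}
Suppose that the $Q$-$Q$-bimodule $H_\Delta$ is a multiple of $L^2(Q)$. Then $G_1$ is finite. If also $B_1'\cap Q=\C$, then $G_1$ is trivial.
\end{lemma}

\begin{proof}
A central vector $\sum_h\xi_h\otimes\lambda_h$ satisfies $w_g\xi_hw_g^*=\xi_{gh}$, and each $\xi_h$ commutes with $B_1$. Thus $\|\xi_h\|_2$ is independent of $h$, and $G_1$ is finite. If $B_1'\cap Q=\C$, the $\xi_h$ are equal scalars. Then $H_\Delta\cong L^2(Q)$, while its right dimension over $Q$ is $|G_1|$.
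\end{proof}

\section{Results from rigidity theory}

We need two theorems on amalgamated free products.

\begin{theorem}[Theorem 4.3 of \cite{IPP}]\label{ipp}
Let $\Gamma$ be an ICC group with property (T) and let $Q=Q_1*_SQ_2$. Every non-zero right-finite $L(\Gamma)$-$Q$-bimodule contains a non-zero right-finite $L(\Gamma)$-$Q_i$-subbimodule, for $i=1$ or $i=2$.\qed
\end{theorem}

\begin{theorem}[Theorem A of \cite{Vaes14}]\label{vaes}
Let $Q=Q_1*_SQ_2$, let $D\subseteq pQp$ be amenable relative to $Q_1$ or $Q_2$, and let $P$ be the von Neumann algebra generated by the normaliser of $D$ in $pQp$. Then $D\prec S$, or $P\prec Q_i$ for some $i$, or $P$ is amenable relative to $S$.\qed
\end{theorem}

Relative amenability is meant as in \cite{OP}. We use only that it holds for amenable $D$, that it persists when $D$ is made smaller or $S$ larger, and that a property (T) factor $D$ which is amenable relative to $S$ satisfies $D\prec S$.

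The Cowling--Haagerup constant $\cb(\Gamma)$ is the infimum of those $c$ for which the constant function 1 on $\Gamma$ is a pointwise limit of finitely supported functions of Herz--Schur norm at most $c$. For each $k\geq1$, fix a torsion-free cocompact lattice $\Gamma_k$ in $Sp(k+1,1)$. These groups are hyperbolic and ICC, and have property (T).

\begin{theorem}[see \cite{CH}; Theorem 6.14 and Proposition 4.33 of \cite{DGO}]\label{groups}
We have $\cb(\Gamma_k)=2k+1$, while $\cb=1$ for free groups. Each $\Gamma_k$ has a malnormal subgroup isomorphic to $\F_4$.\qed
\end{theorem}

Malnormality says that $\F_4\times\F_4$ acts freely on $\Gamma_k\setminus\F_4$, so that $L(\F_4)\subseteq L(\Gamma_k)$ is coarse. The next lemma is a one-sided form of the invariance of $\cb$ under von Neumann equivalence \cite{Ish}. Its proof adapts the induction of multipliers of Cowling and Zimmer \cite{CZ}.

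\begin{lemma}\label{constant}
Let $\Gamma,\Sigma$ be countable groups with $\Gamma$ ICC. If there is a non-zero admissible right-finite $L(\Gamma)$-$(L(\Sigma)\otimes N)$-bimodule $K$, then $\cb(\Gamma)\leq\cb(\Sigma)$.
\end{lemma}

\begin{proof}
Let $K$ be given by $\theta:L(\Gamma)\to p(L(\Sigma)\otimes\Mn(N))p$, and write $\theta(u_g)=\sum_s\lambda_s\otimes\theta_s(g)$. For a finitely supported $\phi$ on $\Sigma$, with multiplier $m_\phi$, put
$$\hat\phi(g)=\tau(p)^{-1}\tau\big((m_\phi\otimes id)(\theta(u_g))\,\theta(u_g)^*\big)=\tau(p)^{-1}\sum_s\phi(s)\|\theta_s(g)\|_2^2.$$
Then $\hat\phi(g)=\tau(\Phi(u_g)u_g^*)$, where $\Phi$ is the compression of $m_\phi\otimes id$ to $\theta(L(\Gamma))$ by the conditional expectation. By Haagerup's averaging argument, the Herz--Schur norm of $\hat\phi$ is at most $\|\Phi\|_{cb}$, and hence at most that of $\phi$. If $\phi\to1$ pointwise and boundedly, then $\hat\phi\to1$ pointwise.

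Let $e_s$ be the projection of $\ell^2(\Sigma)$ onto $\C\delta_s$. In $pL^2(B(\ell^2(\Sigma))\otimes\Mn(N))p=K\otimes_N\overline K$ we have
$$\|\theta_s(g)\|_2^2=\langle\theta(u_g)\,pe_1p\,\theta(u_g)^*,\,pe_sp\rangle.$$
By admissibility $K\otimes_N\overline K$ is coarse, so $\Gamma$ acts on it by conjugation as a subrepresentation of a multiple of the regular one. Thus $\hat\phi$ is in the Fourier algebra of $\Gamma$, and is a limit of finitely supported functions in the Herz--Schur norm.
\end{proof}

\section{The factor $M(G)$}

We begin with two standard facts from free probability. Circular elements have variance 1. Each generates a copy of $L(\F_2)$ and has trivial kernel and cokernel.

\begin{lemma}\label{rotate}
Let $T$, $x$, $y$ be $*$-free, with $x,y$ circular, and let $u\in T$ be unitary. Then $uxu^*$ is circular and $*$-free from $T$. Also $c=(x+uy)/\sqrt2$ and $\tilde c=(x-uy)/\sqrt2$ are circular, and $T$, $c$, $\tilde c$ are $*$-free.
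\end{lemma}

\begin{proof}
Elements $c^i$ form a $*$-free circular family that is $*$-free from $T$ exactly when the only non-zero $T$-valued cumulants of the $c^i$ and their adjoints are $\kappa_2(c^{i*}t,c^i)=\kappa_2(c^it,c^{i*})=\tau(t)$; see \cite{NSS}. Since $\tau$ is a trace, this condition is preserved on multiplying any $c^i$, on either side, by a unitary of $T$. By multilinearity it is preserved by real orthogonal changes of variables.
\end{proof}

The second fact is the Fock space description of $C=T*W^*(x)*W^*(y)$; see \cite{Shl}. For $t_i\in T$ and letters $\epsilon_i\in\{x,x^*,y,y^*\}$, let $[t_0\epsilon_1t_1\cdots\epsilon_mt_m]$ be the component of this product that is orthogonal to all products with fewer than $m$ letters. For a fixed word $\epsilon_1\cdots\epsilon_m$, the bracket is an isometry from $L^2(T)^{\otimes(m+1)}$ into $L^2(C)$, and $L^2(C)$ is the orthogonal sum of the images over all words. We call $m$ the degree. Left multiplication by $T$ acts on the first tensor factor. Brackets and products are expressed through each other by contracting subwords $\epsilon t\epsilon^*$ to $\tau(t)$. Hence, if $A\subseteq T$ and $c$ is $x$, $y$ or $(x+uy)/\sqrt2$, then $L^2(W^*(A,c))$ is spanned by the brackets $[a_0\delta_1a_1\cdots\delta_ma_m]$ with $a_i\in A$ and $\delta_i\in\{c,c^*\}$, expanded multilinearly.

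Now fix a countable group $G$. Put $A=L(\F_2)$ and $T_0=L(G)$, with canonical unitaries $v_g$. For $k\geq1$, put $T_k=L(\Gamma_k)$, with canonical unitaries $u_s$, and use Theorem \ref{groups} to fix coarse inclusions
$$A\subseteq A*L(\F_2)=L(\F_4)\subseteq T_k.$$
Choose a finite generating set $Z_k$ of $\Gamma_k$ that contains 1. With $X$, $x_k$, $y_k$ circular, let
$$C_0=T_0*A*W^*(X),\qquad C_k=T_k*W^*(x_k)*W^*(y_k)\quad(k\geq1).$$
The \emph{distinguished elements} of $C_0$ are the $v_gXv_g^*$, for $g\in G$. Those of $C_k$ are $x_k$, $y_k$ and the $(x_k+u_sy_k)/\sqrt2$, for $s\in Z_k$.

List the distinguished elements of all the $C_k$ as $c_1,c_2,\ldots$, in such a way that $c_j$ belongs to a $C_k$ with $k<j$. (Order them arbitrarily in a sequence, and at step $j$ take the first unused one from $C_0,\ldots,C_{j-1}$.) We call $j$ a \emph{child} of $k$. This makes $\{0,1,2,\ldots\}$ a tree with root 0.

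If $j$ is a child of $k$, put $S_j=W^*(A,c_j)\subseteq C_k$. By Lemma \ref{rotate}, $S_j=A*W^*(c_j)$ and
\begin{equation}\label{split}
C_k=D_j*_AS_j,
\end{equation}
where $D_j=T_0*A$ if $k=0$, and $D_j=T_k*W^*(\tilde c_j)$ for a suitable circular $\tilde c_j$ if $k\geq1$. Identify $S_j$ with $L(\F_4)\subseteq T_j\subseteq C_j$ by an isomorphism that is the identity on $A$. Finally, set
$$M_0=C_0,\qquad M_j=M_{j-1}*_{S_j}C_j,$$
and let $M=M(G)$ be the tracial inductive limit of the $M_j$.

All the $T_j$ with $j\geq1$ contain the same copy of $A$. Since $c_j\in T_j$, these factors and the $v_g$ generate $M$. By associativity of amalgamated free products, each edge of the tree gives a splitting
$$M=M_j^-*_{S_j}M_j^+,$$
where $M_j^+$ is generated by the $C_i$ with $i$ equal to $j$ or a descendant of $j$, and $M_j^-$ by the remaining $C_i$.

\begin{proposition}\label{structure}
Let $i,j\geq1$ and $k\geq0$.
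\begin{itemize}
\item[(1)] The subalgebras $A$, $W^*(c_j)$, $T_k$, $C_k$ and $M_j^\pm$ are coarse in $M$. In particular $M$ is a $II_1$ factor, in which $A$ and $W^*(c_j)$ are irreducible.
\item[(2)] $T_i\not\prec S_j$. If $T_i$ is contained in one of $M_j^\pm$, then it does not intertwine into the other. In particular, $T_i\not\prec T_j$ for $i<j$.
\item[(3)] The $T_i$-$T_0$-bimodule $L^2(M)$ is coarse.
\item[(4)] If $j$ is a child of $i$, then the $T_i$-$T_j$-bimodule $L^2(M)$ is the sum of a coarse bimodule and one of the form $L^2(T_i)\otimes_AL$.
\item[(5)] The algebra $B$ generated by all the $v_gT_iv_g^*$ is an irreducible subfactor, and $M=B\rtimes G$.
\end{itemize}
\end{proposition}

\begin{proof}
(1) Free factors are coarse by (F1). So $S_j\subseteq T_j\subseteq C_j$ is coarse, as is $A\subseteq D_j$. By \eqref{split} and (F1), $S_j$ is also coarse in the algebra of its parent. Induction and (F1) now show that $M_{j-1}$ and $C_j$ are coarse in $M_j$. Hence each $C_k$ is coarse in $M$, and so are $T_k$, $S_j$, $A$ and $W^*(c_j)$. Then $S_j$ is coarse in both $M_j^\pm$, and (F1) applies once more.

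(2) By Lemma \ref{constant} and Theorem \ref{groups}, every $T_i$-$S_j$-bimodule is weakly mixing. Now apply (F2) and Lemma \ref{mixing}(1). If $i<j$, then $T_i\subseteq M_j^-$ and $T_j\subseteq M_j^+$.

(3) Take the child $j$ of the root with $T_i\subseteq M_j^+$. By (F2), the $T_i$-$T_0$-bimodule $L^2(M)$ has the form $L\otimes_{S_j}L^2(M_j^-)$. As an $S_j$-$T_0$-bimodule, $L^2(M_j^-)\ominus L^2(C_0)$ is coarse by (1), and $L^2(C_0)$ is coarse because $C_0=S_j*T_0$.

(4) By (F2), the bimodule has the form $L^2(M_j^-)\otimes_{S_j}L_1$. Up to coarse summands, we may replace $L^2(M_j^-)$ by $L^2(C_i)$, which has the form $L^2(D_j)\otimes_AL_2$ by \eqref{split}. We may then replace $L^2(D_j)$ by $L^2(T_i)$.

(5) Suppose that $Q_1=B_1\rtimes G$, with comultiplication $\Delta$, and that $Q=Q_1*_SQ_2$ with $S\subseteq B_1$. Since $E_{S\otimes L(G)}(\Delta(m))=E_S(m)\otimes1$, the algebras $\Delta(Q_1)$ and $Q_2\otimes1$ are free over $S\otimes1$. So $\Delta$ extends to a trace-preserving map on $Q$ which is $m\mapsto m\otimes1$ on $Q_2$. It has the same form on the algebra $B_2$ generated by $B_1$ and the $v_gQ_2v_g^*$. Therefore $\tau(bv_g)=0$ for $b\in B_2$ and $g\neq1$, that is, $Q=B_2\rtimes G$. Apply this first to $T_0*(A*W^*(X))$, which is the group case of the free product picture of \cite{KS}, and then to each $M_j$. Irreducibility holds because $A\subseteq B$.
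\end{proof}

\section{Determination of the position of the $T_k$}

In this section and the next, $H$ is a coupling of $M=M(G)$ with auxiliary algebra $N$. We first put it in a normal form.

\begin{theorem}\label{normal}
There are a projection $p\in\Mn(A\otimes N)$ and an identification of the right $M\otimes N$-module $H$ with $p(\C^n\otimes L^2(M\otimes N))$, under which the left action $\theta:M\to p\Mn(M\otimes N)p$ satisfies, for all $k\geq1$,
$$\theta(T_k)\subseteq\Mn(T_k\otimes N)\qquad\text{and}\qquad E_{\Mn(T_k\otimes N)}(\theta(y_k))=0.$$
\end{theorem}

Property (T) will move each $T_i$ into some $T_k$, the Cowling--Haagerup constants will force $k=i$, and the common subalgebra $A$ will let us use a single conjugation for all $i$.

\begin{lemma}\label{locate}
For each $i\geq1$, the spaces $H^r(T_i,T_k)M$, with $k\geq0$, span a dense subspace of $H$.
\end{lemma}

\begin{proof}
Let $H_0$ be the orthogonal complement of their span, and suppose that $H_0\neq0$. It is a right-finite $T_i$-$(M\otimes N)$-bimodule, given say by $\psi:T_i\to q\Mn(M\otimes N)q$. Let $E_j$ be the expectation onto $\Mn(M_j\otimes N)$, with Jones projection $e_j$. In $H_0\otimes_{M_j\otimes N}\overline{H_0}$ we have, for every $s\in\Gamma_i$,
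$$\langle\psi(u_s)\,qe_jq\,\psi(u_s)^*,\,qe_jq\rangle=\|E_j(\psi(u_s))\|_2^2\longrightarrow\|q\|_2^2.$$
By property (T) there is a non-zero central vector for some $j$. So $H_0$ has a non-zero right-finite $T_i$-$(M_j\otimes N)$-subbimodule.

Now $M_j\otimes N=(M_{j-1}\otimes N)*_{S_j\otimes N}(C_j\otimes N)$, and each $C_k\otimes N$ is a free product over $N$ of $T_k\otimes N$ and a copy of $L(\F_4)\otimes N$. Repeated use of Theorem \ref{ipp} gives a non-zero $T_i$-subbimodule of $H_0$ that is right-finite over some $T_k\otimes N$ or over such a copy. The first possibility contradicts the definition of $H_0$, and the second contradicts Lemma \ref{constant}.
\end{proof}

\begin{lemma}\label{diagonal}
If $i,k\geq1$ and $H^r(T_i,T_k)\neq0$, then $i=k$.
\end{lemma}

\begin{proof}
Lemma \ref{constant} gives $i\leq k$. By the mirror images of Lemmas \ref{locate} and \ref{induce}, $H$ is spanned by the subspaces $L^2(M)\otimes_{T_m}H^l(T_m,T_k)$, with $m\geq0$. So one of these is not weakly mixing as a $T_i$-$(T_k\otimes N)$-bimodule. For this $m$, Lemma \ref{mixing}(1) shows that $T_i\prec T_m$. Parts (3) and (2) of Proposition \ref{structure} then give $1\leq m\leq i$. Since $H^l(T_m,T_k)\neq0$, Lemma \ref{constant} applied to $\overline H$ gives $k\leq m$. Thus $i\leq k\leq m\leq i$.
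\end{proof}

Write $K_i=H^r(T_i,T_i)$ for $i\geq1$.

\begin{lemma}\label{generate}
For each $i\geq1$, $H=K_i\otimes_{T_i}L^2(M)$.
\end{lemma}

\begin{proof}
Put $L_i=H^r(T_i,T_0)$. By Lemmas \ref{induce}, \ref{locate} and \ref{diagonal}, $H$ is spanned by $K_i\otimes_{T_i}L^2(M)$ and $L_i\otimes_{T_0}L^2(M)$. We must show that $L_i=0$.

Let $D\subseteq T_i$ be diffuse. By Proposition \ref{structure} and Lemma \ref{mixing}(2), both $K_i\otimes_{T_i}L^2(M)$ and $L_i\otimes_{T_0}(L^2(M)\ominus L^2(T_0))$ are weakly mixing $D$-$(T_0\otimes N)$-bimodules. Hence $H^r(D,T_0)=L_i$. Taking $D=A$, we see that $L=L_i$ does not depend on $i$, and so is invariant under all the $T_i$. As $X$ and $v_gXv_g^*$ each lie in some $T_i$, we also have
$$v_gL=v_gH^r(W^*(X),T_0)=H^r(W^*(v_gXv_g^*),T_0)=L.$$
Thus $L$ is a left $M\otimes N^{op}$-submodule of $H$. The canonical unitaries $a\neq1$ of $A$ satisfy $E_{T_0}(a)=0$, so the spaces $La$, for $a\in\F_2$, are mutually orthogonal copies of $L$. Since $H$ has finite dimension over $M\otimes N^{op}$, this forces $L=0$.
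\end{proof}

\begin{proof}[Proof of Theorem \ref{normal}]
Put $K=H^r(A,A)$. We claim that $KM$ spans $H$. Let $K^\circ$ be the orthogonal complement of $(K\cap K_1)T_1$ in $K_1$. It is an $A$-$(T_1\otimes N)$-bimodule that is weakly mixing over $A\otimes N$. Let $j$ be a child of 1. By Proposition \ref{structure}(4) and both parts of Lemma \ref{mixing}, $K^\circ\otimes_{T_1}L^2(M)$ is a weakly mixing $A$-$(T_j\otimes N)$-bimodule. It is therefore orthogonal to $K_j$. Being a right $M$-module, it is zero by Lemma \ref{generate}. So $K^\circ=0$, and the claim follows.

By Lemma \ref{induce}, $H=K\otimes_AL^2(M)$. Since $A$ and $M$ are factors, the centre-valued dimension of $K$ over $A\otimes N$ equals that of $H$ over $M\otimes N$, and is bounded. We may therefore write $K=p(\C^n\otimes L^2(A\otimes N))$ and $H=p(\C^n\otimes L^2(M\otimes N))$. We now have
$$H=K_k\otimes_{T_k}L^2(M)=(K\otimes_AL^2(T_k))\otimes_{T_k}L^2(M).$$
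Applying Lemma \ref{induce}(1) to both expressions gives
$$K_k=H^r(A,T_k)=p(\C^n\otimes L^2(T_k\otimes N)).$$
This space is invariant under $\theta(T_k)$, which is the first assertion.

For the second, put $K_k^l=H^l(T_k,T_k)$. The mirror image of Lemma \ref{generate} says that $H=L^2(M)\otimes_{T_k}K^l_k$. By Lemma \ref{mixing}(1), $(L^2(M)\ominus L^2(T_k))\otimes_{T_k}K_k^l$ is a weakly mixing $T_k$-$(T_k\otimes N)$-bimodule, so $K_k\subseteq K_k^l$. Since $E_{T_k}(y_k)=0$, the space $y_kK_k^l$ is orthogonal to $K_k^l$. Hence $y_kK_k$ is orthogonal to $K_k$, as required.
\end{proof}

\section{Determination of the couplings}

Given a unitary representation $(\pi,V)$ of $G$, let $H_\pi$ be the $M$-$M$-bimodule $V\otimes L^2(M)$ with
$$bv_g\cdot(\eta\otimes\zeta)\cdot m=\pi(g)\eta\otimes bv_g\zeta m\qquad(b\in B,\ g\in G,\ m\in M).$$

\begin{theorem}\label{couplings}
Every coupling of $M(G)$ is isomorphic, as a bimodule, to some $H_\pi$.
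\end{theorem}

We will show that $\theta(y_k)$ is a linear word in $y_k$, whose coefficient supplies enough $T_k$-central vectors. Keep the notation of Theorem \ref{normal}, and put $P=\Mn(N)$, so that $\theta$ takes values in $M\otimes P$. Fix $k\geq1$, and abbreviate $T=T_k$, $x=x_k$, $y=y_k$ and $z_s=(x+u_sy)/\sqrt2$. Everything rests on the relations
\begin{equation}\label{relation}
\sqrt2\,\theta(z_s)=\theta(x)+\theta(u_s)\theta(y)\qquad(s\in Z_k),
\end{equation}
in which $\theta(u_s)$ is a unitary of $p(T\otimes P)p$.

\begin{lemma}\label{edge}
If $c$ is a distinguished element of $C_k$, then $\theta(c)\in W^*(A,c)\otimes P$.
\end{lemma}

\begin{proof}
Let $c=c_j$. By Theorem \ref{normal}, $\theta(c)\in T_j\otimes P$. The algebra $M_j^-$ contains $T$, and also $T_i$ for every other child $i$ of $k$. One of the relations \eqref{relation} expresses $\theta(c)$ through $\theta(u_s)$ and the images of two other distinguished elements. Hence $\theta(c)\in M_j^-\otimes P$. Since $E_{M_j^-}(T_j)=S_j$, we get $\theta(c)\in S_j\otimes P$.
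\end{proof}

The part of $L^2(C_k\otimes P)$ that belongs to a one-letter word $\epsilon$ is a copy of $L^2(T\otimes P)\otimes L^2(T)$. We write $\xi\mapsto\xi\#\epsilon$ for the identification, so that $((t\otimes w)\otimes t')\#\epsilon=t\epsilon t'\otimes w$. For $t\in T$, the products $\theta(t)\xi$ and $\xi t$ refer to the first tensor factor of $\xi$.

\begin{proposition}\label{linear}
We have $\theta(y)=\xi\#y$, where $\theta(t)\xi=\xi t$ for all $t\in T$.
\end{proposition}

\begin{proof}
By Lemma \ref{edge}, both sides of \eqref{relation} can be expanded in the Fock space. The expansion of $\theta(x)$ involves only words in $x,x^*$, and that of $\theta(u_s)\theta(y)$ only words in $y,y^*$. So $\theta(z_s)$ has no component along any mixed word.

Let $\zeta$ be the component of $\theta(z_s)$ of degree $m\geq2$. It is a limit of sums of brackets in $z_s,z_s^*$ with coefficients in $A$. Substitute $z_s=(x+u_sy)/\sqrt2$, and keep only the words whose first letter is $x$ or $x^*$ and whose other letters are $y$ or $y^*$. This operation multiplies tensor factors by unitaries, and sends different words to different words. It is therefore $2^{-m/2}$ times an isometry. As it annihilates $\zeta$, we have $\zeta=0$. By \eqref{relation}, $\theta(y)$ also has degree at most one. Its component of degree zero vanishes by Theorem \ref{normal}.

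The component of degree one of $\sqrt2\,\theta(z_s)$ has the form
$$\xi_s\#x+(\xi_su_s)\#y+\eta_s\#x^*+((1\otimes u_s^*)\eta_s)\#y^*.$$
Comparing the coefficients of $x$ and $x^*$ in \eqref{relation} shows that $\xi_s=\xi$ and $\eta_s=\eta$ do not depend on $s$. Taking $s=1$ then gives $\theta(y)=\xi\#y+\eta\#y^*$, with $p\xi=\xi$ and $p\eta=\eta$. Comparing the coefficients of $y$ and $y^*$ for general $s$, we find
$$\theta(u_s)\xi=\xi u_s,\qquad(\theta(u_s)\otimes u_s)\eta=\eta.$$
These identities extend from $Z_k$ to all of $\Gamma_k$, and the first extends to $T$ by normality. By Fell's absorption principle, $s\mapsto\theta(u_s)\otimes u_s$ is a multiple of the regular representation of the infinite group $\Gamma_k$. Hence $\eta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{couplings}]
Let $V_k$ be the space of $T_k$-central vectors of $H$. It is invariant under $N$. Let $q$ be the projection of $K_k$ onto the orthogonal complement of $(V_k\cap K_k)T_k$. It commutes with the right action of $T_k\otimes N$, and so lies in $p(T_k\otimes P)p$.

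Expand the vector $\xi$ of Proposition \ref{linear} in an orthonormal basis of its second tensor factor. The coefficients are matrices whose columns lie in $V_k\cap K_k$. Hence $q\xi=0$, and so $q\theta(y_k)=0$. Since $y_k$ has dense range, $q=0$. Therefore $V_kM$ spans $H$.

The $M$-valued inner product of two vectors of $V_k$ commutes with $T_k$, and is thus a scalar. So $H=V_k\otimes L^2(M)$ as a $T_k$-$M$-bimodule. If $D\subseteq T_k$ is irreducible in $M$, it follows that the $D$-central vectors of $H$ are exactly those of $V_k$. Taking $D=A$ shows that $V=V_k$ is independent of $k$. Taking $D=W^*(c_k)$ shows that $V$ is also the space of $W^*(c_k)$-central vectors, for every $k$.

If $\eta\in V$, then $\eta$ is central for $W^*(X)$, so $v_g\eta v_g^*$ is central for $W^*(v_gXv_g^*)$ and lies in $V$. Thus $\pi(g)\eta=v_g\eta v_g^*$ defines a unitary representation of $G$ on $V$. The left actions of the $T_k$ and the $v_g$ on $V\otimes L^2(M)$ are those of $H_\pi$, and these elements generate $M$.
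\end{proof}

\section{Conclusion}

Recall that a subalgebra of a $II_1$ factor $Q$ is \emph{regular} if its normaliser generates $Q$. A regular subalgebra is diffuse or finite-dimensional. Indeed, if it has a minimal projection, then the supremum of its minimal projections of that trace is invariant under the normaliser, and so equals 1.

\begin{proposition}\label{commutant}
If $B_1$ is a diffuse regular subalgebra of an amplification $Q$ of $M(G)$, then $B_1'\cap Q$ is finite-dimensional.
\end{proposition}

\begin{proof}
Write $Q=p\Mn(M)p$. Choose a child $j$ of 1, and write $M=M^-*_SM^+$ for the corresponding splitting. We apply Theorem \ref{vaes} to the induced splitting of $\Mn(M)$. Up to unitary conjugacy, $Q$ contains amplifications of $T_1\subseteq M^-$ and of $T_j\subseteq M^+$. So by Proposition \ref{structure}(2), $Q\not\prec M^\pm$, and $Q$ is not amenable relative to $S$.

Let $D\subseteq Q$ be diffuse, and take $H=p(\C^n\otimes L^2(M))$ and $N=\C$. The space $H^r(D,M^\pm)$ is invariant under the normaliser of $D$, and has finite dimension over $M^\pm$ by Lemma \ref{induce}(2). So if $D\prec M^\pm$, the same is true of the algebra generated by its normaliser. In particular, $B_1\not\prec M^\pm$. Theorem \ref{vaes} now shows that $B_1$ is not amenable relative to $M^-$.

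The algebra $B_1'\cap Q$ is regular. If it were infinite-dimensional, it would contain a diffuse abelian algebra $D$, whose normaliser contains the unitaries of $B_1$. By Theorem \ref{vaes} and the previous paragraph, either $B_1\prec M^\pm$ or $B_1$ is amenable relative to $S\subseteq M^-$. Both have been excluded.
\end{proof}

\begin{theorem}\label{main}
Let $Q$ be any amplification of the separable $II_1$ factor $M(\{1\})$.
\begin{itemize}
\item[(1)] $Q$ is not isomorphic to $B_1\rtimes_{\sigma,c}G_1$ for any trace-preserving cocycle action of an infinite countable group $G_1$ on a tracial von Neumann algebra $B_1$.
\item[(2)] Every regular von Neumann subalgebra of $Q$ is either finite-dimensional or equal to $D'\cap Q$ for a finite-dimensional $D\subseteq Q$. In the second case it has finite index.
\end{itemize}
\end{theorem}

\begin{proof}
By Theorem \ref{couplings}, every coupling of $Q$ is a multiple of $L^2(Q)$. So (1) follows from Lemma \ref{crossed}. An irreducible regular subfactor is the base of a cocycle crossed product decomposition, the group being its normaliser modulo its unitary group. By the same lemma, no amplification of $Q$ has a proper irreducible regular subfactor.

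Let $B_1\subseteq Q$ be regular and diffuse. By Proposition \ref{commutant}, $D=B_1'\cap Q$ is finite-dimensional. Let $e$ be a minimal projection of $D$, so that $B_1e\subseteq eQe$ is an irreducible subfactor. If $u$ normalises $B_1$, then $e'=ueu^*$ is also minimal in $D$. So $ee'$ is either zero or a multiple of a partial isometry $w\in D$ with $w^*w=e'$ and $ww^*=e$. Thus $eue=ee'u$ is zero or a multiple of $wu$, which is a unitary of $eQe$ normalising $B_1e$. Hence $B_1e$ is regular in $eQe$, and therefore $B_1e=eQe$.

Choose one minimal projection $e_i$ in each simple summand of $D$. Then $D'\cap Q\cong\oplus_ie_iQe_i$, and $B_1$ maps onto each summand. So $B_1=D'\cap Q$ unless some $e_i$ and $e_j$, with $i\neq j$, lie under the same minimal central projection of $B_1$. In that case $be_i\mapsto be_j$ is an isomorphism of $e_iQe_i$ onto $e_jQe_j$. It defines a $Q$-$Q$-bimodule of index one, which is a coupling with $N=\C$ and hence is trivial. This gives a non-zero $w\in e_jQe_i$ that commutes with $B_1$. But then $w\in e_jDe_i=0$, a contradiction.
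\end{proof}

\begin{remark}
The construction works with lattices in $Sp(n_k,1)$, for any sequence $2\leq n_1<n_2<\cdots$. For trivial $G$, the proofs of Lemmas \ref{locate} and \ref{diagonal} apply without change to a finite index bimodule between two of the resulting factors, and show that the two sequences have the same terms. So there are $2^{\aleph_0}$ pairwise non-stably isomorphic factors that satisfy Theorem \ref{main}.
\end{remark}

\begin{remark}
For general $G$, suppose that $M(G)=B_1\rtimes_{\sigma,c}G_1$. The coupling $H_\Delta$ is isomorphic to $L^2(M)\otimes_{B_1}L^2(M)$, through $m\otimes m'\mapsto\Delta(m)(m'\otimes1)$, and by Theorem \ref{couplings} it has a non-zero $B$-central vector. Hence $B\prec B_1$. In this sense $B$ is the smallest base of any cocycle crossed product decomposition of $M(G)$.
\end{remark}

A quasi-regular subfactor need not give rise to a coupling, so our method does not reach the following natural strengthening of Theorem \ref{main}, which we leave open.

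\begin{conjecture}
There is a separable $II_1$ factor that has no proper irreducible quasi-regular subfactor.
\end{conjecture}

\end{document}
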